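\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}
\renewcommand{\u}{{\bf u}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Dv}{\operatorname{div}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\hg}{\hat g}
\newcommand{\eps}{\varepsilon}

\title[Failure of the energy equality]{Failure of the energy equality for the compressible Navier-Stokes equations with power-law bulk viscosity or non-monotone pressure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that finite energy weak solutions of the unforced compressible Navier-Stokes equations, with constant positive shear viscosity, can violate the energy equality in two and in three dimensions. Our main result concerns the Vaigant-Kazhikhov system, with pressure $\rho^\gamma$ and bulk viscosity $\rho^\beta$, for all $\beta>N/2$ and $1<\gamma\le\beta$. A vacuum cavity collapses, and a fraction of the initial energy arbitrarily close to one concentrates at a point and disappears. The solution also has a continuum of continuations that satisfy the energy inequality. In two dimensions, where the system is globally well posed for regular data, the initial density may be taken in $L^p$ for any finite $p$. The same loss of energy occurs with constant viscosities for an explicit non-monotone pressure of polynomial growth.
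\end{abstract}
\maketitle

\section{Introduction}
We study the energy balance for the barotropic Navier-Stokes equations in $\R^N$, $N=2,3$,
\begin{equation}\label{NS}
\begin{split}
&\rho_t+\Dv(\rho\u)=0,\\
&(\rho\u)_t+\Dv(\rho\u\otimes\u)+\nabla P(\rho)=2\mu\Dv\mathbb D\u+\nabla(\lambda(\rho)\Dv\u),
\end{split}
\end{equation}
with initial data
\begin{equation}\label{ID}
\rho|_{t=0}=\rho_0,\qquad \rho\u|_{t=0}=\rho_0\u_0 .
\end{equation}
Here $\rho$ is the density, $\u$ the velocity, $\mathbb D\u$ the symmetric part of $\nabla\u$, and $\mu>0$ is a constant. We treat the Vaigant-Kazhikhov laws
\begin{equation}\label{VK}
P(\rho)=\rho^\gamma,\qquad \lambda(\rho)=\rho^\beta,
\end{equation}
and also the case of constant $\lambda$. Let $H$ be the pressure potential, $\rho H'-H=P$, so that $H=\rho^\gamma/(\gamma-1)$ under \eqref{VK}. Put
\[
\mathcal E(t)=\int_{\R^N}\Big(\frac12\rho|\u|^2+H(\rho)\Big)dx,\qquad
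\mathcal D(t)=\int_{\R^N}\big(2\mu|\mathbb D\u|^2+\lambda(\rho)|\Dv\u|^2\big)dx .
\]
Smooth solutions satisfy the energy equality
\begin{equation}\label{EE}
\mathcal E(t)+\int_0^t\mathcal D=\mathcal E(0).
\end{equation}

The weak solutions of Lions \cite{Lions} and Feireisl-Novotn\'y-Petzeltov\'a \cite{FNP} come only with an inequality in place of \eqref{EE}. Yu \cite{Yu} asked when equality holds and gave the first sufficient conditions, in the spirit of Shinbrot's criterion \cite{Sh} for incompressible flow. They require a bounded density, $\nabla\sqrt\rho\in L^\infty_tL^2_x$ and extra integrability of $\u$. The conditions have since been relaxed, and extended to boundaries, general viscosities and unbounded densities \cite{ADSW,CLWX,CZZZ,NNT,YWW,YWY}. These results leave open whether any condition is needed. Convex integration produces solutions that break the energy balance, both for incompressible \cite{BV} and for compressible \cite{HZ} flow, but outside the class $\nabla\u\in L^2_{t,x}$.

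The system \eqref{NS}, \eqref{VK} is the one for which a positive answer would seem most likely. For $N=2$ it has global strong solutions for large regular data. This was proved by Vaigant-Kazhikhov \cite{VK} for $\beta>3$, and later for $\beta>4/3$ \cite{HL,JWX}, for radial flows with $\beta>1$ \cite{HSYY}, and recently for $\beta=1$ \cite{FHL,LLY}. We prove that for finite energy data the answer is nevertheless negative. We know of no earlier counterexample to \eqref{EE} for this system.

The mechanism is the collapse of an empty cavity. Rayleigh \cite{Ray} found that in an ideal incompressible liquid the kinetic energy concentrates at the centre, and Zababakhin observed that viscosity need not prevent this, see \cite{Za}. Compressibility is the obstacle. In Hunter's self-similar collapse \cite{Hu} the energy near the cavity tends to zero. We remove this obstacle by letting the initial density grow towards the wall of the cavity. The bulk viscosity then makes the fluid more rigid at each smaller scale, and the losses at all scales are summable. The density gradient also confines the kinetic energy near the cavity, which is why the construction works in the plane. To control the density we integrate the momentum equation in time along particles, as in \cite{KS,VK}. To construct solutions we use a semi-discrete Lagrangian scheme, a method familiar from the work of Hoff \cite{Ho}.

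\begin{Definition}\label{def}
A pair $(\rho,\u)$ is a global \emph{weak solution} of \eqref{NS}-\eqref{ID} if, for every $T>0$,
\begin{itemize}
\item $\rho\ge0$, $\rho\in C([0,T];L^1)$, $\u\in L^2(0,T;H^1_{\rm loc})$, $\nabla\u\in L^2(0,T;L^2)$, $\mathcal E\in L^\infty(0,T)$ and $\mathcal D\in L^1(0,T)$;
\item $P(\rho)$ and $\lambda(\rho)\Dv\u$ belong to $L^1((0,T)\times\R^N)$, \eqref{NS} holds in distributions, and the continuity equation holds in the renormalized sense;
\item $\rho\u$ is continuous on $[0,T]$ with values in distributions, and \eqref{ID} holds.
\end{itemize}
Then $\mathcal E(t)$ is defined for every $t$, with $\rho|\u|^2=|\rho\u|^2/\rho$, and is lower semicontinuous. A weak solution is a \emph{finite energy weak solution} if $\mathcal E(t)+\int_{t'}^t\mathcal D\le\mathcal E(t')$ for $t'=0$ and almost every $t'>0$, and all $t\ge t'$.
\end{Definition}

\begin{Theorem}\label{T1}
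Assume \eqref{VK} with $\mu>0$, $\beta>N/2$ and $1<\gamma\le\beta$. Let $0<\eta<1/2$, and let
\[
\beta\le p<\infty\quad\text{if }N=2,\qquad \beta\le p<3(\beta-1)\quad\text{if }N=3 .
\]
There are radial data, with $\rho_0\in L^p$ compactly supported and $\u_0$ bounded and Lipschitz, a time $t_*>0$, a number $E_*\ge(1-\eta)\mathcal E(0)>0$, and global radial weak solutions $(\rho^e,\u^e)$, $0\le e\le2$, with $\rho^e\in L^\infty(0,\infty;L^p)$, such that the following hold.
\begin{enumerate}
\item[(i)] The solutions coincide on $[0,t_*]$, and for every $r>0$
\begin{equation}\label{conc}
\operatorname*{ess\,liminf}_{t\uparrow t_*}\int_{|x|<r}\frac12\rho|\u|^2\,dx\ge E_* .
\end{equation}
\item[(ii)] For $0\le e\le1$, $(\rho^e,\u^e)$ is a finite energy weak solution, and
\begin{equation}\label{loss}
\mathcal E(t)+\int_0^t\mathcal D\le\mathcal E(0)-(1-e^2)E_*\qquad\text{for all }t\ge t_* .
\end{equation}
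\item[(iii)] Different values of $e\in(0,2]$ give different solutions. For $e=2$ we have $\mathcal E(t)>\mathcal E(0)$ on a set of times of positive measure.
\end{enumerate}
\end{Theorem}

\begin{Remark}
Thus finite energy weak solutions need not satisfy \eqref{EE} and are not unique, and a weak solution in the energy class need not satisfy the energy inequality. The parameter $e$ is a coefficient of restitution for the cavity. The loss at time $t_*$ does not depend on the continuation: any weak solution that agrees with ours before $t_*$ has the same state at $t_*$, and so satisfies \eqref{loss} there with $e=0$.
\end{Remark}

\begin{Remark}
For $N=2$, Theorem \ref{T1} covers all $\beta>1$ and all finite $p\ge\beta$. So the boundedness of the initial density in the global theory cited above cannot be replaced by any $L^p$ bound, when $\gamma\le\beta$.
\end{Remark}

With constant viscosities, the pressure can supply the rigidity.

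\begin{Theorem}\label{T2}
Let $\mu>0$ and $\lambda$ be constants with $2\mu+N\lambda\ge0$. Let $\gamma>1$, $q\ge\max\{10,3\gamma\}$, and
\[
H(\rho)=\frac{\rho^\gamma}{\gamma-1}+\zeta(\rho)\,\rho^q\sin^2(\pi\log_2\rho),\qquad P=\rho H'-H,
\]
where $\zeta$ is smooth, $0\le\zeta\le1$, $\zeta=0$ near $0$, and $\zeta=1$ for large $\rho$. For every $0<\eta<1/2$ there are radial data of finite energy, a time $t_*>0$, a number $E_*\ge(1-\eta)\mathcal E(0)>0$, and a global finite energy weak solution that satisfies \eqref{conc}, and \eqref{loss} with $e=0$.
\end{Theorem}

\begin{Remark}
The pressure in Theorem \ref{T2} grows polynomially and can be made equal to $\rho^\gamma$ on any bounded range of densities. It is not monotone and not bounded below, so it lies outside the usual existence theories. We do not settle the case of constant viscosities with $P=\rho^\gamma$ at all densities. The two theorems show that a proof of \eqref{EE} in that case would have to use both the form of the viscosity and the form of the pressure at high density. In both theorems the initial density is unbounded and has vacuum.
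\end{Remark}

\section{Proof of main results}
Subsection 2.1 proves Theorem \ref{T1}. Subsection 2.2 gives the changes needed for Theorem \ref{T2}.

\subsection{Proof of Theorem \ref{T1}}
Fix $a$ with $\frac{N-2}{N(\beta-1)}<a<\frac1p$, and put $\theta=2-\frac2N$ and $b=a+\theta-1$. Then
\begin{equation}\label{exp}
0<b<a\beta<1 .
\end{equation}
Unless otherwise stated, the constants $c$, $C$ and those implicit in $\lesssim$, $\approx$, $O(\cdot)$ depend only on the exponents.

\smallskip\noindent\emph{Scaling and initial data.}
Write $(\rho,\u)(t,x)=(K\tilde\rho,U\tilde\u)(Ut/R,x/R)$. The new unknowns solve \eqref{NS} with viscosities $\mu/(KUR)$, $\lambda(K\tilde\rho)/(KUR)$ and pressure $P(K\tilde\rho)/(KU^2)$. The quantities $\mathcal E$ and $\int\mathcal D$ are multiplied by the same constant. By choosing $K,U,R$ we may therefore assume
\[
\nu(\rho):=2\mu+\lambda(\rho)=\eps+\kappa\rho^\beta,\qquad P(\rho)=\kappa^{-1}\rho^\gamma,
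\]
with any $0<\eps\le1\le\kappa$. We shall take $\eps$ small and then $\kappa$ large.

Let $y=|x|^N/N$ and $\omega_N=|\mathbb S^{N-1}|$. For a radial field $\u=w(y)\,x/|x|^N$ we have
\[
dx=\omega_N\,dy,\quad \Dv\u=w_y,\quad \u\cdot\nabla y=w,\quad |\u|^2=g(y)w^2,\quad g(y):=(Ny)^{-\theta}.
\]
We write $\hg=-g'=\theta g/y$. If $w(0)=0$ and $w_y\in L^2$ has bounded support, then $\u=\nabla\Delta^{-1}\Dv\u$. In that case $\|\nabla\u\|_2=\|\Dv\u\|_2$, the viscous force is $\nabla(\nu\Dv\u)$, and $\mathcal D=\int\nu|\Dv\u|^2dx$.

Define $\varrho(s)=2^k$ for $2^{-(k+1)/a}<s\le2^{-k/a}$, $k\ge0$. Thus $\varrho\ge1$ and $\varrho(s)\approx s^{-a}$ on $(0,1]$. The data are
\[
\rho_0=\varrho(y-1)\mathbf 1_{\{1<y<2\}},\qquad \u_0=-\min\{y,1\}\frac{x}{|x|^N}.
\]

\smallskip\noindent\emph{The approximate system.}
Let $h=1/n$, $s_i=ih$, $m_i=h\varrho(\min\{s_{i+1},1\})$ for $0\le i\le n$, and $\varrho_j=\varrho(s_j)$ for $1\le j\le n$. The unknowns are $0<y_0<\dots<y_n$, and $y_0$ is the position of the wall of the cavity. Put $w_i=\dot y_i$, $g_i=g(y_i)$, $\hg_i=\hg(y_i)$ and, for $1\le j\le n$,
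\[
J_j=\frac{y_j-y_{j-1}}h,\qquad \rho_j=\frac{\varrho_j}{J_j},\qquad \sigma_j=\nu(\rho_j)\frac{\dot J_j}{J_j}-P(\rho_j).
\]
The stresses in the cavity and in the outer vacuum are
\[
\sigma_0=\eps\Big(1+\frac h{y_0}\Big)\frac{w_0}{y_0},\qquad \sigma_{n+1}=0 .
\]
The term $h/y_0$ keeps the cavity open and will vanish in the limit. We solve
\begin{equation}\label{ODE}
m_i\Big(\frac d{dt}(g_iw_i)+\frac12\hg_iw_i^2\Big)=\sigma_{i+1}-\sigma_i,\qquad y_i(0)=1+s_i,\quad w_i(0)=-1 .
\end{equation}
Write $\la f\ra=\sum_im_if_i$. Multiplying \eqref{ODE} by $w_i$ and summing gives $\dot E=-D$, where
\[
E=\frac12\la gw^2\ra+\sum_jhJ_jH(\rho_j),\qquad D=\sigma_0w_0+\sum_jh\,\nu(\rho_j)\frac{\dot J_j^2}{J_j}.
\]
On bounded time intervals the bound on $\int D$ controls $|\log y_0|$ and $\sqrt{J_j}$, and the bound on $E$ controls $1/J_j$ and then $w_i$. Hence solutions are global.

The field $w=\text{const}$ is Rayleigh's incompressible flow. We split it off by setting
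\[
Q=\la g\ra,\quad M=-\la gw\ra,\quad A=\frac MQ,\quad z_i=w_i+A,\quad V=\frac M{\sqrt{2Q}},\quad \ell=Q^{-1/b}.
\]
Then $\ell(0)\approx V(0)\approx1$, and
\begin{equation}\label{split}
\la gz\ra=0,\qquad \tfrac12\la gw^2\ra=V^2+\tfrac12\la gz^2\ra,\qquad E(0)=V(0)^2+O(\kappa^{-1}).
\end{equation}

Fix $e\in[0,2]$. At the first time $\tau=\tau_h$ when $\ell=h$, if there is one, we replace every $w_i$ by $w_i+(1+e)A$ and then continue with \eqref{ODE}. This is done only once. It leaves $z$ unchanged and replaces $V$ by $-eV$. It changes $w_i$ by $O(h^{b/2})$, because $A=\sqrt2\,V\ell^{b/2}$. Hence
\begin{equation}\label{DE}
E(t)+\int_0^tD=E(0)-(1-e^2)V(\tau-)^2\mathbf 1_{\{t\ge\tau\}}\le4E(0)\lesssim1 .
\end{equation}

\begin{Lemma}\label{L1}
Suppose that all $J_j\ge1/2$ on $[0,t]$. Then on this interval
\begin{gather}
m_ig_i\lesssim hs_i^{-1-b}\quad(i\ge1),\qquad \sum_{s_i\ge s}m_ig_i\lesssim s^{-b}\quad(s>0),\label{sum}\\
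w_i^2\le\eps^{-1}y_iD,\qquad g_iw_i^2\lesssim\eps^{-1}(s_i+h)^{1-\theta}D\quad(i\ge0).\label{wD}
\end{gather}
If $1\le j<j'\le n+1$ and $\sum_{j\le i<j'}m_ig_i\le S$ on $[0,t]$, then
\begin{equation}\label{imp}
\Big|\int_0^t(\sigma_{j'}-\sigma_j)\Big|\lesssim S^{1/2}+\eps^{-1}S .
\end{equation}
\end{Lemma}
\begin{proof}
We have $y_i\ge s_i/2$ and $a+\theta=1+b$, which gives \eqref{sum}. The first bound in \eqref{wD} is the Cauchy-Schwarz inequality applied to $w_i=w_0+\sum_{j\le i}h\dot J_j$. It implies the second for $i\ge1$. For $i=0$ use $D\ge\eps(y_0+h)w_0^2/y_0^2$ and $1\le\theta<2$.

For \eqref{imp}, sum \eqref{ODE} over $j\le i<j'$ and integrate, separately before and after $\tau$. The boundary terms are at most $(2ES)^{1/2}$. Since $\hg_iw_i^2\le\theta\eps^{-1}g_iD$, the remaining term is $O(\eps^{-1}S)$.
\end{proof}

The next lemma shows that the shell keeps its density profile.

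\begin{Lemma}\label{L2}
Let $T_0>0$. If $\kappa$ is large, depending on $\eps$ and $T_0$, then $J_j\ge1/2$ for all $t$, and $J_j\le2$ for $t\le T_0$. Moreover, for every $T$, the $J_j$ are bounded on $[0,T]$ uniformly in $j$ and $h$.
\end{Lemma}
\begin{proof}
Let $\Lambda(\rho)=\eps\log\rho+\kappa\rho^\beta/\beta$, so that $\rho\Lambda'=\nu$. By the definition of $\sigma_j$,
\begin{equation}\label{Lam}
\Lambda(\rho_j(t))+\int_0^tP(\rho_j)=\Lambda(\varrho_j)+\Pi_j(t),\qquad \Pi_j(t):=-\int_0^t\sigma_j .
\end{equation}
As long as all $J_i\ge1/2$, Lemma \ref{L1} with $j'=n+1$ gives
\begin{equation}\label{Pi}
|\Pi_j|\lesssim\eps^{-1}s_j^{-b}\lesssim\eps^{-1}s_j^{a\beta-b}\varrho_j^\beta\le\eps^{-1}\varrho_j^\beta .
\end{equation}
If $J_j$ is the first to reach $1/2$, then $\Lambda(\rho_j)-\Lambda(\varrho_j)\ge\kappa\varrho_j^\beta$. This contradicts \eqref{Lam} and \eqref{Pi} for large $\kappa$. So $\rho_j\le2\varrho_j$ for all time, and $P(\rho_j)\lesssim\varrho_j^\beta$ because $\gamma\le\beta$. If $J_j=2$ at a time $t\le T_0$, then
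\[
\kappa\varrho_j^\beta/(2\beta)\le\Lambda(\varrho_j)-\Lambda(\rho_j)\lesssim(\eps^{-1}+T_0)\varrho_j^\beta ,
\]
which is also impossible for large $\kappa$.

Now let $t\le T$. While $\rho_j\ge1$ we have $P(\rho_j)\le\Lambda(\rho_j)\le(\eps+\kappa)\rho_j^\beta$. So $Z=\Lambda(\rho_j)-\Pi_j$ satisfies $\dot Z\ge-Z-\Pi_j$, and
\[
(\eps+\kappa)\rho_j^\beta\ge\exp(-T)\Lambda(\varrho_j)-2\sup|\Pi_j| .
\]
By \eqref{exp} and \eqref{Pi} there are $s_T,c_T>0$ such that this gives $\rho_j\ge c_T\varrho_j>1$ whenever $s_j\le s_T$. For these $j$ the condition $\rho_j\ge1$ therefore persists on $[0,T]$. For $s_j>s_T$, \eqref{Lam} bounds $\Lambda(\rho_j)$ from below, and hence bounds $\rho_j$ away from zero.
\end{proof}

Call a time $t\le T_0$ \emph{admissible} if $h/2\le\ell(t)\le2\ell(0)$. At such a time
\begin{equation}\label{size}
y_0\approx\ell,\qquad \la\hg\ra\approx Q/\ell,\qquad \hg_i\lesssim g_i/\ell,\qquad |\dot\ell|\lesssim\ell^{b/2}.
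\end{equation}
Indeed, $m_0g_0\le Q\lesssim h^{-b}$ gives $y_0\gtrsim h$. Since $y_i\approx y_0+s_i$, it follows that $Q\approx\int_0^1s^{-a}(y_0+s)^{-\theta}ds$. As $Q\gtrsim1$, we get $y_0\lesssim1$ and $Q\approx y_0^{-b}$. In the same way $\la\hg\ra\approx y_0^{-1-b}$. Finally $|\dot Q|\le\la\hg|w|\ra\lesssim Q^{1/2}/\ell$, which gives the last bound.

Put $\Omega=\ell^{b/2-1}$. This is the natural rate of collapse at the scale $\ell$. The following lemma is the heart of the proof.

\begin{Lemma}\label{L3}
There is $\vartheta>0$, depending only on the exponents, with the following property. Let $\alpha$ be small, $\eps=\alpha^2$, and $\kappa$ large depending on $\alpha$ and $T_0$. Put $\xi=\alpha\ell^\vartheta$ and $X=\xi(\Omega+D)$. Then at admissible times $t\ne\tau$,
\begin{equation}\label{key}
\frac d{dt}\log\ell=-c(t)V\Omega+O(X),\qquad |\dot V|\lesssim X,\qquad\text{where }c(t)\approx1 .
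\end{equation}
\end{Lemma}
\begin{proof}
We have $\dot Q=-\la\hg w\ra$, and summing \eqref{ODE} gives $\dot M=\sigma_0+\frac12\la\hg w^2\ra$. Since $w^2+Aw=z^2-Az$, it follows that
\begin{equation}\label{id}
\frac d{dt}\log\ell=-\frac{A\la\hg\ra}{bQ}+\frac{\la\hg z\ra}{bQ},\qquad
\dot V=\frac{\sigma_0+\frac12\la\hg z^2\ra}{\sqrt{2Q}}-\frac V2\,\frac{\la\hg z\ra}Q .
\end{equation}
By \eqref{size}, $A\la\hg\ra/(bQ)=c(t)V\Omega$ with $c(t)\approx1$. Also $\sigma_0^2\lesssim\eps D/\ell$. So if $\vartheta\le b/4$,
\begin{equation}\label{cav}
Q^{-1/2}|\sigma_0|\lesssim\alpha\ell^{b/4}(\Omega D)^{1/2}\lesssim X .
\end{equation}

To estimate the terms containing $z$, we cut the shell at $L=\ell\xi^{-2/b}$. By \eqref{sum} and $\la gz^2\ra\lesssim1$,
\begin{equation}\label{out}
\sum_{s_i>L}m_ig_i\lesssim\xi^2Q,\qquad \sum_{s_i>L}m_ig_i|z_i|\lesssim\xi Q^{1/2}.
\end{equation}
Let $\chi_i=\chi(s_i/L)$, where $\chi$ is smooth, $0\le\chi\le1$, $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Then $\la\chi g\ra\ge Q/2$ for small $\alpha$. Define
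\[
k_i=\frac{\chi_i}Q\Big(\hg_i-\frac{\la\chi\hg\ra}{\la\chi g\ra}g_i\Big),\qquad\text{so that}\qquad \la k\ra=0,\quad \la|k|\ra\lesssim\frac1\ell .
\]
Using $\la gz\ra=0$ and \eqref{out}, we obtain
\begin{equation}\label{T}
Q^{-1}\la\hg z\ra=\la kz\ra+O(\xi\Omega)=\la k(w-w_0)\ra+O(\xi\Omega).
\end{equation}
So far we have used only \eqref{DE} and $1/2\le J_j\le2$.

Now we use the bulk viscosity. Let $F=\ell^{-b/2}\max_{s_i\le2L}|w_i-w_0|$. Since $\nu(\rho_j)\gtrsim\kappa s_j^{-a\beta}$, the Cauchy-Schwarz inequality gives $\ell^bF^2\lesssim\kappa^{-1}L^{1+a\beta}D$. Hence
\[
\Omega F^2\lesssim\kappa^{-1}\ell^{a\beta-b/2}\xi^{-2(1+a\beta)/b}D\le\xi^2D ,
\]
provided that $\vartheta\,(2+2(1+a\beta)/b)\le a\beta-b/2$ and $\kappa$ is large. Therefore
\[
|\la k(w-w_0)\ra|\lesssim\Omega F\le\xi\Omega+\Omega F^2/\xi\lesssim X .
\]
Next, $\la\chi g\ra z_0=-\la\chi g(w-w_0)\ra-\la(1-\chi)gz\ra$. With \eqref{out} this shows that $|z_i|\lesssim\ell^{b/2}(F+\xi)$ for $s_i\le L$. For $s_i>L$ we have $\hg_i\lesssim g_i/L$. Thus
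\[
Q^{-1/2}\la\hg z^2\ra\lesssim\Omega\,(F^2+\xi^2+\xi^{2/b})\lesssim X .
\]
Inserting these bounds in \eqref{id} proves \eqref{key}.
\end{proof}

\begin{Lemma}\label{L4}
One can fix $T_0$, depending only on the exponents, so that for small $\alpha$ and small $h$ we have $\tau\le T_0-1$ and, for $t<\tau$,
\begin{gather}
\ell(t)^{1-b/2}\approx h^{1-b/2}+|t-\tau|,\label{rate}\\
V(t)\ge V(0)-C\alpha,\label{Vlow}\\
|V(t)-V(\tau-)|\lesssim\ell(t)^\vartheta .\label{Vin}
\end{gather}
If $e>0$, there is $t_e>0$, independent of $h$, such that for $\tau<t<\tau+t_e$ we have \eqref{rate} and
\begin{equation}\label{Vout}
|V(t)+eV(\tau-)|\lesssim\ell(t)^\vartheta ,
\end{equation}
with constants that also depend on $e$. All these times are admissible.
\end{Lemma}
\begin{proof}
Let $[0,t_1)$ be the largest subinterval of $[0,\min\{\tau,T_0\})$ on which $V>V(0)/2$ and $\ell<2\ell(0)$. For small $\alpha$, \eqref{key} gives on it
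\begin{equation}\label{down}
\frac d{dt}\log\ell\le-c\Omega+C\alpha D .
\end{equation}
Hence $\ell(t)\le\frac32\ell(t')$ for $t'\le t$. Multiplying \eqref{down} by $\ell^r$, $r>0$, and integrating, we get
\[
\int_{t'}^t\ell^r\Omega\le C_r\,\ell(t')^r .
\]
The choices $r=1-b/2$ and $r=\vartheta$ yield
\begin{equation}\label{int}
t-t'\lesssim\ell(t')^{1-b/2},\qquad \int_{t'}^tX\lesssim\alpha\,\ell(t')^\vartheta .
\end{equation}
By \eqref{key}, the second bound gives \eqref{Vlow} on $[0,t_1)$. So neither the condition on $V$ nor the condition on $\ell$ fails at $t_1$. The first bound gives $t_1\le C_1$, with $C_1$ independent of $T_0$ and $\alpha$. With $T_0=C_1+1$ we conclude that $t_1=\tau$. Now \eqref{Vin} follows from \eqref{int}. So does \eqref{rate}, since $\ell\ge h$, and $\ell^{1-b/2}$ is Lipschitz by \eqref{size}.

Let $e>0$. We have $V(\tau+)\le-\frac34eV(0)$. Consider the largest interval starting at $\tau$ on which $t<T_0$, $V<-eV(0)/2$ and $h/2<\ell<\ell_e$, where $\ell_e$ is small depending on $e$. There \eqref{key} gives $\frac d{dt}\log\ell\ge ce\Omega-C\alpha D$. As before, $\ell(t')\le\frac32\ell(t)$ for $t'\le t$, and
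\[
t-\tau\le C_e\,\ell(t)^{1-b/2},\qquad \int_\tau^tX\le C_e\,\ell(t)^\vartheta .
\]
This proves \eqref{rate} and \eqref{Vout} on the interval. For small $\ell_e$ it also shows that the interval can end only when $\ell=\ell_e$ or $t=T_0$. By \eqref{size} its length is bounded below independently of $h$.
\end{proof}

From now on $\alpha$, $\eps$ and $\kappa$ are fixed. Constants may depend on them and on a final time $T$, but not on $h$. There is $c>0$ such that, for $h\le s\le1$,
\begin{equation}\label{tail}
\int_0^T\Big(\sum_{s_i\le s}m_ig_iw_i^2+\sum_{0<s_j\le s}h\big(H(\rho_j)+|P(\rho_j)|+|\sigma_j|\big)\Big)dt\le Cs^c .
\end{equation}
Indeed, the first sum is at most $Cs^{1-b}D$ by \eqref{wD}. For the second, use $\rho_j\le2\varrho_j$, $a\gamma\le a\beta<1$, and
\[
\sum_{0<s_j\le s}h\,\nu(\rho_j)\frac{|\dot J_j|}{J_j}\le CD^{1/2}\Big(\sum_{0<s_j\le s}h\,\nu(\rho_j)\Big)^{1/2}.
\]

\begin{Lemma}\label{L5}
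Along a subsequence $h\to0$, the approximate solutions converge to a global radial weak solution of \eqref{NS}-\eqref{ID}. Moreover $\omega_NE(0)\to\mathcal E(0)$, $\omega_NE(t)\to\mathcal E(t)$ for almost every $t$, and $\int_{t'}^t\mathcal D\le\omega_N\liminf\int_{t'}^tD$ for all $t'<t$.
\end{Lemma}
\begin{proof}
We work on $[0,T]$ and use a diagonal argument in $T$. Let $y^h(t,s)$ be the piecewise linear interpolant of the $y_i$, and put $w^h=y^h_t$ and $J^h=y^h_s$. Let $\varrho^h,\rho^h,\sigma^h$ equal $\varrho_j,\rho_j,\sigma_j$ on $(s_{j-1},s_j]$. By Lemma \ref{L2} and \eqref{DE}, $1/2\le J^h\le C$, $\sqrt{y_0}$ is bounded in $H^1(0,T)$, and $w^h$ is bounded in $L^2(0,T;H^1(0,1))$. So along a subsequence $y^h\to y$ uniformly and $w^h\rightharpoonup w=y_t$.

\emph{Step 1: $w^h\to w$ in $L^2(0,T;C[0,1])$.}
Let $0<\underline s<1$ and $\phi\in C_c^\infty(\underline s,1)$. By \eqref{ODE} and \eqref{tail}, $\sum_im_ig_iw_i\phi(s_i)$ is bounded in $BV(0,T)$, hence compact in $L^2(0,T)$. Its difference from $\int g(y)w^h\phi\varrho\,ds$ tends to zero in $L^2(0,T)$, because $\sum m_i\delta_{s_i}\rightharpoonup\varrho\,ds$ and $w^h$ is bounded in $L^2_tH^1_s$. By compactness of $H^1\subset C$, for each $\delta>0$ there are finitely many such $\phi_k$ with
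\[
\|v\|_{C[\underline s,1]}\le\delta\|v\|_{H^1(\underline s,1)}+C_\delta\sum_k\Big|\int v\phi_k\varrho\,ds\Big| .
\]
Taking $v=g(y)(w^h-w)$ gives the convergence on $[\underline s,1]$. The oscillation of $w^h$ on $[0,\underline s]$ is at most $\underline s^{1/2}\|w^h_s\|_{L^2}$, and the claim follows.

\emph{Step 2: $J^h\to J=y_s$ in $L^2$.}
Fix a point $s>0$ at which $\varrho$ is continuous, and let $s\in(s_{j-1},s_j]$. By \eqref{ODE},
\[
\Pi_j(t)=\sum_{i\ge j}m_i\Big([g_iw_i]_0^t+\frac12\int_0^t\hg_iw_i^2\Big)+O(h^{b/2}s^{-b}).
\]
By Step 1 this converges in $L^1(0,T)$. The values $\rho^h(t,s)$ lie in a compact subset of $(0,\infty)$, on which $\Lambda$ is bi-Lipschitz and $P$ is Lipschitz. So \eqref{Lam} and Gronwall's inequality show that $\rho^h(\cdot,s)$ is Cauchy in $L^1(0,T)$. Dominated convergence proves the claim. It follows that
\[
\sigma^h\rightharpoonup\sigma:=\nu(\varrho/J)J_t/J-P(\varrho/J)\quad\text{in }L^2((0,T)\times(\underline s,1))\text{ for each }\underline s>0 .
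\]

\emph{Step 3: the Eulerian fields.}
Let $Y(t)=y(t,0)$. Then $\sqrt Y\in H^1(0,T)$, and $\dot Y=0$ almost everywhere on $\{Y=0\}$. At points with $|x|^N/N=y(t,s)$ put $\rho=\varrho(s)/J(t,s)$ and $\u=w(t,s)x/|x|^N$. Elsewhere put $\rho=0$, with $\u=\dot Yx/(NY)$ in the cavity and $\u=w(t,1)x/|x|^N$ outside the shell. In the shell, the cavity and the exterior, $\Dv\u$ equals $J_t/J$, $\dot Y/Y$ and $0$ respectively. The assertion about $\mathcal D$ follows by weak lower semicontinuity. The assertions about $\mathcal E$ follow from Steps 1 and 2 and \eqref{tail}.

For $f(0)=0$ and radial $\phi$ we have $\int f(\rho)\phi\,dx=\omega_N\int_0^1f(\varrho/J)J\phi(t,y)\,ds$. Differentiating in $t$ gives the continuity equation and its renormalized form. Since $J\in C([0,T];L^2)$, the same formula shows that $\rho$ is weakly continuous in $L^r$, with continuous norm, for $1<r<1/a$. Hence $\rho\in C([0,T];L^r)$. Since $J\ge1/2$, also $\rho\in L^\infty(0,\infty;L^r)$.

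\emph{Step 4: the momentum equation.}
By averaging over rotations it suffices to use test fields $\varphi=\psi(t,y)x/|x|^N\in C_c^\infty([0,T)\times\R^N)$. For these, $\psi/y$, $\psi_t/y$ and $\psi_y=\Dv\varphi$ are bounded and continuous. Multiply \eqref{ODE} by $\psi(t,y_i)$, sum and integrate:
\begin{multline*}
\int_0^T\Big\la gw\psi_t+gw^2\psi_y-\frac12\hg w^2\psi\Big\ra dt+\la gw\psi\ra(0)+(1+e)A(\tau-)\la g\psi\ra(\tau)\\
=\int_0^T\Big(\sigma_0\psi(t,y_0)+\int_0^1\sigma^h\psi_y(t,y^h)J^h\,ds\Big)dt .
\end{multline*}
At time $\tau$ we have $y_i\gtrsim s_i+h$, so $|\la g\psi\ra|\le C\la y^{1-\theta}\ra\le C$ because $b<1$. The term at time $\tau$ is therefore $O(h^{b/2})$. The part of $\sigma_0\psi(t,y_0)$ containing $h/y_0$ is at most $C\eps h|w_0|/y_0\le C(hD)^{1/2}$, and so disappears too. The rest of this term converges to $\eps\dot Y\psi(t,Y)/Y=\int_0^Y\nu(0)\Dv\u\,\psi_y\,dy$. The other terms converge by Steps 1 and 2 and \eqref{tail}. Since $\u\cdot\varphi_t=gw\psi_t$ and $\u\otimes\u:\nabla\varphi=gw^2\psi_y-\frac12\hg w^2\psi$, the limit is
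\[
\iint\big(\rho\u\cdot\varphi_t+\rho\u\otimes\u:\nabla\varphi\big)+\int\rho_0\u_0\cdot\varphi(0)=\iint\big(\nu(\rho)\Dv\u-P(\rho)\big)\Dv\varphi .
\]
This is the momentum equation with its initial condition. It also gives the continuity of $\rho\u$ in time. The integrability of $P(\rho)$ and $\lambda(\rho)\Dv\u$ follows from \eqref{tail}.
\end{proof}

We can now finish the proof. Choose a subsequence as in Lemma \ref{L5} for $e=0$, along which also $\tau_h\to t_*$ and $V(\tau_h-)\to V_*$. By \eqref{rate}, $t_*>0$. For every other $e$, pass to a further subsequence. The approximate solutions do not depend on $e$ before $\tau_h$, so the limits coincide on $[0,t_*]$. Put $E_*=\omega_NV_*^2$. By \eqref{split} and \eqref{Vlow}, $E_*\ge(1-\eta)\mathcal E(0)$ if $\alpha$ was chosen small and $\kappa$ large.

Let $e\le1$. Passing to the limit in \eqref{DE} gives
\[
\mathcal E(t)+\int_{t'}^t\mathcal D\le\mathcal E(t')-(1-e^2)E_*\mathbf 1_{\{t'<t_*\le t\}}
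\]
for $t'=0$ and almost every $t'$, and for almost every $t>t'$. Approaching $t$ from the right and using lower semicontinuity, we obtain it for all $t\ge t'$. This proves (ii).

For $t<t_*$, and for $t_*<t<t_*+t_e$ if $e>0$, \eqref{size} and \eqref{rate} keep $y_0$ away from zero. So for almost every such $t$, the quantities $\omega_NQ$, $\omega_NM$ and $\sqrt{\omega_N}\,V$ converge to
\[
\mathcal Q=\int\frac{\rho}{|x|^{2N-2}}\,dx,\qquad \mathcal M=-\int\frac{\rho\u\cdot x}{|x|^N}\,dx,\qquad \mathcal V=\frac{\mathcal M}{\sqrt{2\mathcal Q}} .
\]
By Lemma \ref{L4}, outside a null set of times,
\[
\lim_{t\uparrow t_*}\mathcal Q=\infty,\qquad \lim_{t\uparrow t_*}\mathcal V=\sqrt{E_*},\qquad \lim_{t\downarrow t_*}\mathcal V=-e\sqrt{E_*}\quad(e>0).
\]
The contribution of $\{|x|\ge r\}$ to $\mathcal M$ is bounded. The Cauchy-Schwarz inequality on $\{|x|<r\}$ therefore gives
\[
|\mathcal V|\le\Big(\int_{|x|<r}\frac12\rho|\u|^2dx\Big)^{1/2}+C_r\mathcal Q^{-1/2},
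\]
which proves (i). The limit of $\mathcal V$ from the right determines $e$. For $e=2$ we have $\mathcal E\ge\mathcal V^2\to4E_*>\mathcal E(0)$ as $t\downarrow t_*$. This proves (iii) and completes the proof of Theorem \ref{T1}. \qed

\subsection{Proof of Theorem \ref{T2}}
Since $q\ge10$, we can choose $a$ so that, with $b=a+\theta-1$ as before,
\begin{equation}\label{exp2}
1+b<aq<\tfrac32 .
\end{equation}
Then $0<b<1/2$ and $a\gamma<1/2$. In the scaling, let $K$ be a large power of $2$ and $U^2=K^{(q+\gamma)/2-1}$. With $\kappa=K^{(q-\gamma)/2}$ and a suitable $R$, we obtain $\nu=\eps$ and
\[
H(\rho)=\frac{\rho^\gamma}{\kappa(\gamma-1)}+\kappa W(\rho)\quad\text{for }\rho\ge\tfrac12,\qquad W(\rho)=\rho^q\sin^2(\pi\log_2\rho).
\]
Here $\eps$ is arbitrary and $\kappa$ is as large as we wish. We use the same data and the same approximate system, with $e=0$. Since $W(\varrho_j)=0$, the relations \eqref{split}, \eqref{DE} and Lemma \ref{L1} remain valid. So does \eqref{Lam}, with $\Lambda=\eps\log\rho$. We have to replace Lemma \ref{L2}, the use of the bulk viscosity in Lemma \ref{L3}, and the proof of \eqref{tail}.

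We have $W(2\rho)=2^qW(\rho)$, $W(1)=W'(1)=0$ and $W''(1)>0$. Hence there is $c_0\in(0,1/2)$ such that, on the interval $|\log J|\le c_0$, the function $J\mapsto P(\varrho_j/J)$ is decreasing and, with $\rho=\varrho_j/J$,
\begin{equation}\label{well}
\kappa W(\rho)\approx(1-J)\big(P(\rho)-\kappa^{-1}\rho^\gamma\big)\approx\kappa\varrho_j^q(J-1)^2 .
\end{equation}

\begin{Lemma}\label{L6}
If $\kappa$ is large, depending on $\eps$, then $|\log J_j|<c_0$ for all $j$ and all $t$. Moreover
\begin{equation}\label{rigid}
\sum_{j\le i}h|J_j-1|\lesssim\kappa^{-1/2}s_i^{(1+aq)/2}.
\end{equation}
\end{Lemma}
\begin{proof}
Suppose that $t_1$ is the first time when $|\log J_j|=c_0$ for some $j$. Let $\Delta=c_1\eps^2s_j^{1+b}$ with $c_1$ small, and consider the indices $i$ with $\varrho_i=\varrho_j$ and $|s_i-s_j|\le\Delta$. The interval on which $\varrho=\varrho_j$ has length at least $s_j/2$, so there are at least $\Delta/(2h)$ such indices. By \eqref{sum} and \eqref{imp}, the function $G(t)=\eps^{-1}\int_0^t(\sigma_i-\sigma_j)$ satisfies $|G|\lesssim\sqrt{c_1}$ on $[0,t_1]$.

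The difference $f=\log J_i-\log J_j$ vanishes at $t=0$. By the monotonicity of $P$ in the well,
\[
\dot f=\dot G+\eps^{-1}\big(P(\rho_i)-P(\rho_j)\big)=\dot G-d(t)f,\qquad d(t)\ge0 .
\]
Hence $|f|\le2\sup|G|\le c_0/2$ if $c_1$ is small. So $|\log J_i(t_1)|\ge c_0/2$ for all these $i$. By \eqref{well} and \eqref{exp2},
\[
E(t_1)\gtrsim\kappa\varrho_j^q\Delta\gtrsim\kappa\eps^2s_j^{1+b-aq}\ge\kappa\eps^2 .
\]
This contradicts \eqref{DE} for large $\kappa$. Finally, \eqref{rigid} follows from $\sum_jh\kappa\varrho_j^q(J_j-1)^2\lesssim1$ and the Cauchy-Schwarz inequality.
\end{proof}

In particular $1/2\le J_j\le2$ for all time. With $\eps=\alpha^2$ and the notation of Lemma \ref{L3}, the formulas \eqref{size} and \eqref{id}--\eqref{T} therefore still hold. We treat the main term of \eqref{T} by integrating by parts in time. Let
\[
B=\la k\,(y-y_0-s)\ra .
\]
If $\vartheta\,(1+(1+aq)/b)\le(aq-1)/2$ and $\kappa$ is large, \eqref{rigid} gives $|y_i-y_0-s_i|\le\xi\ell$ for $s_i\le2L$. Hence $|B|\lesssim\xi$. From \eqref{size} and $\la g|w|\ra\lesssim Q^{1/2}$ we get
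\[
|\dot\chi_i|\lesssim\Omega,\qquad \la|\dot g|\ra\lesssim Q\Omega,\qquad \Big\la\Big|\frac{d\hg}{dt}\Big|\Big\ra\lesssim\frac{Q\Omega}\ell,\qquad\text{and so}\qquad \la|\dot k|\ra\lesssim\frac\Omega\ell .
\]
Thus \eqref{T} becomes $Q^{-1}\la\hg z\ra=\dot B+O(\xi\Omega)$. Put $\tilde\ell=\ell\exp(-B/b)$ and $\tilde V=V\exp(B/2)$. The term $\la\hg z^2\ra$ in \eqref{id} is nonnegative, so we obtain
\[
\frac d{dt}\log\tilde\ell=-c(t)V\Omega+O(X),\qquad \frac d{dt}\tilde V\ge-CX .
\]
Both $\tilde\ell/\ell$ and $\tilde V/V$ are $1+O(\alpha)$. The first part of the proof of Lemma \ref{L4}, applied to $\tilde\ell$ and $\tilde V$, then shows that $\tau\le T_0-1$ and that \eqref{rate} and \eqref{Vlow} hold for $t<\tau$.

We now fix $\alpha$ and $\kappa$, and allow constants to depend on them and on $T$.

\begin{Lemma}\label{L7}
The estimate \eqref{tail} holds.
\end{Lemma}
\begin{proof}
The kinetic term and the viscous part of $\sigma_j$ are handled as before. For the other terms, fix $l\ge0$ and let $s=2^{-l/a}$, $I=\{j:\varrho_j=2^l\}$, and
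\[
\psi_i=\sum_{j\in I,\ j\le i}h(J_j-1).
\]
Then $\psi_i=0$ unless $s_i\ge cs$. Also $|\psi_i|\le Cs$ and $|\dot\psi_i|\le C(sD)^{1/2}$. Multiplying \eqref{ODE} by $\psi_i$ and summing gives
\[
\sum_{j\in I}h(1-J_j)P(\rho_j)=-\frac d{dt}\Big(\la gw\psi\ra+\eps\sum_{j\in I}h(J_j-1-\log J_j)\Big)+\la gw\dot\psi\ra-\frac12\la\hg w^2\psi\ra .
\]
By Lemma \ref{L1}, the expression in parentheses is $O(s^{1-b/2})$, and the last term is $O(s^{1-b}D)$. Since $b<1/2$,
\[
|\la gw\dot\psi\ra|\le Cs^{1/2}D\sum_{i\ge1}m_ig_iy_i^{1/2}\le Cs^{1/2}D\sum_{i\ge1}hs_i^{-b-1/2}\le Cs^{1/2}D .
\]
Integrate in time, separately before and after $\tau$. Using \eqref{well} and $a\gamma<1/2$, we find
\[
\int_0^T\sum_{j\in I}h\varrho_j^q(J_j-1)^2dt\le Cs^{1/2}.
\]
By \eqref{well} and the Cauchy-Schwarz inequality,
\[
\int_0^T\sum_{j\in I}h\big(H(\rho_j)+|P(\rho_j)|\big)dt\le C\big(s^{1/2}+s^{(3/2-aq)/2}\big).
\]
Both exponents are positive by \eqref{exp2}. Summing over $l$ proves \eqref{tail}.
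\end{proof}

The proof of Lemma \ref{L5} uses only \eqref{DE}, \eqref{Lam}, \eqref{size}, \eqref{tail} and the bounds on $J_j$, so it applies without change. Let $t_*=\lim\tau_h$ along a subsequence, and let $E_*=\omega_N(\lim V(0)-C\alpha)^2$, with $C$ from \eqref{Vlow}. Then $E_*\ge(1-\eta)\mathcal E(0)$ for small $\alpha$ and large $\kappa$. By \eqref{Vlow}, $\omega_N\liminf V(\tau_h-)^2\ge E_*$. So \eqref{DE} gives the energy inequality, and \eqref{loss} with $e=0$. Also $\mathcal V\ge\sqrt{E_*}$ for almost every $t<t_*$, and $\mathcal Q\to\infty$ as $t\uparrow t_*$ by \eqref{rate}. This gives \eqref{conc} as in Subsection 2.1, and completes the proof of Theorem \ref{T2}. \qed

\end{document}
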